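\documentclass[11pt, a4paper]{amsart}
\usepackage[hmargin=3cm, vmargin=2.5cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Hb}{H^2_{\mathrm{b}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title[Banach spaces and bounded cohomology]{Banach spaces as second bounded cohomology of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to isometry, the Banach spaces which occur as the second real bounded cohomology of a finitely generated group: they are the duals of separable Banach spaces. For finitely presented groups, they are the duals of recursively presented Banach spaces. In particular, the non-trivial quasi-morphisms of a finitely presented group can form a separable infinite-dimensional Hilbert space. An appendix answers a question recorded by J.~Button: a finitely presented group with vanishing second bounded cohomology can have a subgroup of index two whose second bounded cohomology is infinite-dimensional.
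\end{abstract}
\maketitle

\section{Introduction}

The \textbf{second bounded cohomology} $\Hb(G)$ of a group $G$ is the space of bounded real $2$-cocycles on $G$ modulo coboundaries of bounded functions. The kernel of the comparison map $\Hb(G) \to H^2(G, \RR)$ is the space of \textbf{non-trivial quasi-morphisms}, that is, of quasi-morphisms modulo homomorphisms and bounded functions. By a theorem of Matsumoto--Morita \cite{MM} and Ivanov \cite{Ivanov}, the supremum norm makes $\Hb(G)$ a Banach space. This paper solves the corresponding realization problem: which Banach spaces arise in this way?

The familiar examples are of two kinds. The space $\Hb(G)$ is finite-dimensional for amenable groups, for higher rank lattices \cite{BM} and for Thompson's group $T$ \cite{FFL}. It is infinite-dimensional for non-abelian free groups \cite{Brooks} and for non-elementary hyperbolic groups \cite{EF}, and for free groups it even contains a copy of $\ell^\infty$ \cite{Rolli}. No intermediate behaviour seems to have been observed. Indeed it is asserted in passing in \cite{Rolli} that $\Hb(G)$ is non-separable as soon as it is infinite-dimensional. Realization problems for the \emph{dimension} of bounded cohomology are studied by Fournier-Facio, L\"oh and Moraschini in \cite{FLM}.

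\medskip
Our answer involves one definition. Let $V = \bigoplus_{\NN} \QQ$. Every separable real Banach space is the Hausdorff completion of $V$ for some seminorm. We call it \textbf{recursively presented} if the seminorm can be chosen so that the ball $\{v \in V \mid \|v\| < 1\}$ is recursively enumerable. A countable group is \textbf{recursively presented} if it has a presentation on a finite or infinite sequence of generators with a recursively enumerable set of relators.

\begin{thm}\label{thm:main}
Let $\mathcal B$ be a real Banach space.
\begin{enumerate}
\item $\mathcal B$ is isometric to $\Hb(G)$ for some finitely generated group $G$ if and only if it is isometric to the dual of a separable Banach space.
\item $\mathcal B$ is isometric to $\Hb(G)$ for some finitely presented group $G$ if and only if it is isometric to the dual of a recursively presented Banach space.
\end{enumerate}
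In both cases, $G$ can be chosen so that every class in $\Hb(G)$ comes from a quasi-morphism.
\end{thm}

\begin{remark}\
\begin{itemize}
\item[(a)] The necessity of these conditions is the easy part. It follows from the duality with $\ell^1$-homology \cite{MM}, and holds for all countable, respectively recursively presented, groups. Similar computability constraints on single numbers, namely on stable commutator lengths and simplicial volumes, were found by Heuer \cite{Heuer} and Heuer--L\"oh \cite{HL}.
\item[(b)] Consequently every recursively presented group has the same second bounded cohomology, norm included, as some finitely presented group. This does not follow from Higman's embedding theorem, which gives no control on the bounded classes of the larger group.
\end{itemize}
\end{remark}

The space $c_0$ is recursively presented, and so is $\ell^q$ for rational $q \geq 1$. We thus obtain the following, which shows in particular that the assertion from \cite{Rolli} mentioned above is not correct.

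\begin{cor}\label{cor:lp}
For each $p \in [1, \infty]$ there is a finitely generated group whose second bounded cohomology and space of non-trivial quasi-morphisms are both isometric to $\ell^p$. If $p$ is rational or infinite, the group may be taken finitely presented. \qed
\end{cor}

Infinite-dimensionality of $\Hb$ passes to subgroups of finite index. In his work on finitely presented groups, Button \cite[\S 2]{Button} points out that it is unknown whether it passes to overgroups of finite index. One of our constructions shows that it does not.

\begin{thm}\label{thm:index}
There is a finitely presented group $G$ with $\Hb(G) = 0$ which has a subgroup of index two with an infinite-dimensional space of non-trivial quasi-morphisms.
\end{thm}

The proof of Theorem~\ref{thm:main} has a geometric half and an algebraic half. In the first, we build a set $\Omega$ with a cocycle $c \colon \Omega^3 \to V$ of norm at most~$1$, and a countable group preserving $c$. Every bounded functional on $V$ then defines a bounded class. We make the group so transitive that $c$ is the only invariant of small triangles, and this excludes all other classes. Highly transitive actions with cohomologically trivial stabilizers have been used to compute bounded cohomology before, notably by Monod--Nariman \cite{MN}. The main point here is a gluing lemma with an arbitrarily small loss in norm. When the pieces meet in single points, it reduces to the median construction used for graphs of groups in \cite{BBFIPP}.

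In the second half we improve the finiteness properties of a group $P$ while keeping $\Hb(P)$ unchanged. We do so by placing $P$ in a group of $P$-valued maps on a Cantor set with an invariant measure, so that cocycles extend by integration. Finite generation comes from a variant of the commutator trick of B.~H. and H.~Neumann \cite{NN}. Finite presentation comes from an ascending HNN extension, as in the theory of endomorphic presentations \cite{Bartholdi}; such extensions are also used in \cite{FLM} to make bounded cohomology vanish.

\medskip
Section~\ref{sec:prel} collects general facts and proves the necessity in Theorem~\ref{thm:main}. Countable, finitely generated and finitely presented groups are then constructed in Sections~\ref{sec:countable}, \ref{sec:fg} and~\ref{sec:fp} respectively. Theorem~\ref{thm:index} is proved in the appendix.

\bigskip \noindent \textbf{Convention.}
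Groups are discrete and isometries are linear. Between Banach spaces, the symbol $\cong$ denotes a surjective isometry. We write $[g,h] = ghg\inv h\inv$.

\section{Homogeneous cocycles, commuting subgroups and the predual}\label{sec:prel}

A class $\kappa \in \Hb(G)$ determines a central extension $\RR \to \tilde G \to G$ and a homogeneous quasi-morphism $q \colon \tilde G \to \RR$ which is the identity on $\RR$. The formula
$$\kappa(g, h) = q(\tilde g \tilde h) - q(\tilde g) - q(\tilde h),$$
where $\tilde g, \tilde h$ are arbitrary lifts, defines the \textbf{homogeneous cocycle} of $\kappa$. It is the unique bounded representative of $\kappa$ which vanishes on all pairs $(g^m, g^n)$, see \cite{Bouarich}. It is invariant under conjugation and compatible with pull-backs. Part (ii) of the next lemma, and its proof, are taken from \cite{FFL}.

\begin{lem}\label{lem:commute}
Let $\kappa \in \Hb(G)$.
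\begin{itemize}
\item[(i)] If $G_1, \dots, G_m < G$ commute pairwise and $g_i, h_i \in G_i$, then
$$\kappa(g_1 \cdots g_m, h_1 \cdots h_m) = \sum_i \kappa(g_i, h_i).$$
\item[(ii)] If $\langle g, h \rangle$ has $m$ pairwise commuting conjugates, then $|\kappa(g,h)| \leq \frac 1 m \sup |\kappa|$.
\end{itemize}
\end{lem}

\begin{proof}
If $g$ and $h$ commute, then $\tilde h \tilde g \tilde h\inv$ and $\tilde g$ are lifts of $g$ with the same value of $q$, so they are equal. Hence the preimages of the $G_i$ commute. Since $q$ is additive on commuting elements, (i) follows. Assertion (ii) follows from (i) and invariance under conjugation.
\end{proof}

We shall also use the following standard facts, see \cite{Gromov} and \cite{Monod}.

\begin{lem}\label{lem:amenable}
Let $N$ be a normal subgroup of $G$.
\begin{itemize}
\item[(i)] If $N$ is amenable, inflation gives $\Hb(G/N) \cong \Hb(G)$.
\item[(ii)] If $G/N$ is amenable, restriction gives $\Hb(G) \cong \Hb(N)^G$. \qed
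\end{itemize}
\end{lem}

\begin{prop}\label{prop:necessary}
If $G$ is countable, then $\Hb(G)$ is isometric to the dual of a separable Banach space $E$. If $G$ is recursively presented, then so is $E$.
\end{prop}

\begin{proof}
We follow \cite{MM}. Let $C_n = \ell^1(G^n)$, with the boundary maps of the bar complex. Let $Z < C_2$ be the space of cycles and $E = Z/\overline{\partial C_3}$. The formula
$$s[g] = \sum_{k \geq 0} 2^{-k-1} [g^{2^k} | g^{2^k}]$$
defines a bounded section $s \colon C_1 \to C_2$ of $\partial$. A bounded cocycle $c$ which vanishes on $Z$ is therefore equal to the coboundary $c \circ s \circ \partial$. On the other hand, by the Hahn--Banach theorem, each functional on $E$ is induced by a cocycle of the same norm. Thus $\Hb(G) \cong E^*$.

The cycles $[g|h] - s\partial[g|h]$ span a dense subspace of $Z$. Listing all pairs of words in the generators, we obtain a map $V \to E$ with dense image. The image of $v$ has norm $<1$ if and only if this is witnessed by a finite rational $3$-chain, a truncation of the series above with its explicit error term, and finitely many equalities between words in $G$. If $G$ is recursively presented, such witnesses can be enumerated.
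\end{proof}

\section{Groups preserving a vector-valued cocycle}\label{sec:countable}

Fix a seminorm on $V$, with Hausdorff completion $E$. This section establishes the following.

\begin{prop}\label{prop:countable}
There is a countable perfect group $A$ with $\Hb(A) \cong E^*$. If the open unit ball of $V$ is recursively enumerable, then $A$ is recursively presented.
\end{prop}

\subsection{Gluing cocycles along a tree}

By a \textbf{cocycle} on a set $\Omega$ we mean an alternating map $c$ on $\Omega^3$ satisfying the simplicial cocycle identity. Its values lie in $V$ unless we say otherwise, and $\|c\|$ is the supremum of their norms. For an antisymmetric map $\beta$ on pairs we put
$$d\beta(x,y,z) = \beta(x,y) + \beta(y,z) + \beta(z,x).$$
Let $\Prob(\Omega) \supset \Omega$ be the set of finitely supported probability measures on $\Omega$ with rational weights. A cocycle extends multi-affinely to a cocycle of the same norm on $\Prob(\Omega)$. Since it is alternating, we have
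\begin{equation}\label{eq:small}
\|c(x,y,z)\| \leq \|c\| \cdot \|x - y\|_1 \qquad \text{for } x,y,z \in \Prob(\Omega).
\end{equation}

\begin{lem}\label{lem:glue}
Let $\cT$ be a tree and let $\Omega$ be a set covered by subsets $\Omega_v$ indexed by the vertices of $\cT$. Assume that for each $x \in \Omega$, the vertices $v$ with $x \in \Omega_v$ form a subtree $\cT_x$. Let $c_v$ be a cocycle on $\Omega_v$ of norm at most $r$. Assume that for each edge $e = \{v,w\}$:
\begin{itemize}
\item[(1)] the set $\Omega_e = \Omega_v \cap \Omega_w$ has one, two or three elements, and $c_v = c_w$ on it;
\item[(2)] $\|c_v(x,y,z)\| \leq \delta$ for all $x,y \in \Omega_e$ and $z \in \Omega_v$, and likewise for $w$.
\end{itemize}
Then the $c_v$ extend to a cocycle on $\Omega$ of norm at most $r + 150\delta$, which is invariant under all automorphisms of these data.
\end{lem}

\begin{proof}
There is an antisymmetric map $\beta$, defined on the pairs lying in a common $\Omega_v$, such that $d\beta = c_v$ on each $\Omega_v$. Indeed a primitive of $c_v$ on $\Omega_e$ extends to a primitive on $\Omega_v$, so we may proceed outwards from a base vertex. In the same way one sees that $\beta$ is unique up to the coboundary of a function on $\Omega$. We extend $\beta$ bi-affinely to each $\Prob(\Omega_v)$.

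Let $u \neq w$ be vertices and let $e_1, \dots, e_n$ be the geodesic from $u$ to $w$. Call an interval $J \subseteq [1,n]$ \emph{full} if the set $\Omega_J = \bigcap_{k \in J} \Omega_{e_k}$ is non-empty. Let $J_1, \dots, J_m$ be the maximal full intervals, from left to right, and let $\nu_j$ be the uniform measure on $\Omega_{J_j}$. These intervals cover $[1,n]$. Hence two consecutive ones overlap or are adjacent, and $\beta(\nu_j, \nu_{j+1})$ is defined. By maximality, the sets $\Omega_{J_j}$ with $k \in J_j$ are disjoint subsets of $\Omega_{e_k}$. Thus each $k$ lies in at most three of the $J_j$. For $a \in \Omega_u$ and $b \in \Omega_w$, put $\nu_0 = a$, $\nu_{m+1} = b$ and
$$S_{u,w}(a,b) = \sum_{j=0}^m \beta(\nu_j, \nu_{j+1}).$$
Put also $S_{u,u} = \beta$. We have $S_{w,u}(b,a) = -S_{u,w}(a,b)$. If $a \in \Omega_u \cap \Omega_w$, then $m=1$ and $S_{u,w}(a,a) = 0$.

Let $v$ be a vertex of the geodesic $[u,w]$. Let $x = a$ if $v = u$, and otherwise let $x \in \Omega_e$, where $e$ is the edge preceding $v$. Choose $y$ likewise on the side of $w$. We claim that
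\begin{equation}\label{eq:cut}
\| S_{u,w}(a,b) - S_{u,v}(a,x) - \beta(x,y) - S_{v,w}(y,b) \| \leq 10 \delta.
\end{equation}
If $u = w$ the left side is zero. If $v = u \neq w$, it equals $\|c_u(a,y,\nu_1)\| \leq \delta$, and the case $v = w$ is symmetric. Assume now that $v$ lies between $e_k$ and $e_{k+1}$. Let $J_p$ be the first interval containing $k$ and $J_q$ the last one containing $k+1$. The maximal full intervals of $[1,k]$ are $J_1, \dots, J_{p-1}$ and $J_p \cap [1,k]$; let $\nu'$ be the measure attached to the latter. Define $\nu''$ similarly from $J_q \cap [k+1,n]$.

If $l = \min J_p$, then $\nu'$ and $\nu_p$ are supported in $\Omega_{e_l}$, while $\nu_{p-1}$ is supported in the set attached to the initial vertex of $e_l$. By (2), inserting $\nu'$ between $\nu_{p-1}$ and $\nu_p$ changes the sum by at most $\delta$. The same holds for inserting $\nu''$ after $\nu_q$. It remains to compare the sums of $\beta$ along the two sequences
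$$\nu', \nu_p, \dots, \nu_q, \nu'' \qquad \text{and} \qquad \nu', x, y, \nu''$$
of $\Prob(\Omega_v)$. Each consists of measures on $\Omega_{e_k}$ followed by measures on $\Omega_{e_{k+1}}$. By (2), their inner terms can be deleted one at a time, each at a cost of at most $\delta$. There are at most $6 + 2$ of them, which proves \eqref{eq:cut}.

Now define $\tilde\beta(a,b) = \beta(a,b)$ if $\cT_a$ meets $\cT_b$. Otherwise put $\tilde\beta(a,b) = S_{u,w}(a,b)$, where $[u,w]$ is the shortest path from $\cT_a$ to $\cT_b$. The cocycle $d\tilde\beta$ extends the $c_v$. It does not depend on the choice of $\beta$, and is therefore invariant under automorphisms.

To estimate it, let $u \in \cT_a$ and $w \in \cT_b$ be arbitrary, and let $v$ be the last vertex of $[u,w]$ in $\cT_a$. Applying \eqref{eq:cut} with $x = a$ to both $[u,w]$ and $[v,w]$, we get $\|S_{u,w}(a,b) - S_{v,w}(a,b)\| \leq 20\delta$. Shortening the other end in the same way yields
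$$\|S_{u,w}(a,b) - \tilde\beta(a,b)\| \leq 40\delta.$$
Finally, given $a_1, a_2, a_3 \in \Omega$, choose $u_i \in \cT_{a_i}$, let $v$ be their median, and choose $x_i \in \Omega_v$ on the side of $u_i$ as in \eqref{eq:cut}. The terms $S_{u_i,v}(a_i,x_i)$ cancel in pairs, and we find
$$\|d\tilde\beta(a_1,a_2,a_3) - c_v(x_1,x_2,x_3)\| \leq 3(40 + 10)\delta. \qedhere$$
\end{proof}

\subsection{Construction of the group}

Put $r_i = 1 - 2^{-i-1}$ and $\delta_i = (r_{i+1} - r_i)/150$. We construct increasing sequences of countable groups $A_i$ and of countable $A_i$-sets $\Omega_i$, with compatible invariant cocycles $c$ of norm at most $r_i$.

The group $A_0$ is trivial. The set $\Omega_0$ consists of two points $o, o'$ and of the vectors $v \in V$ with $\|v\| < 1/4$. Its cocycle is $d\beta$, where $\beta(o',v) = -\beta(v,o') = v$ and $\beta$ vanishes on all other pairs. Thus
\begin{equation}\label{eq:tetra}
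c(o,o',v) = v, \qquad c(o,v,w) = 0, \qquad c(o',v,w) = v - w.
\end{equation}

For a group $K$, let $W(K)$ be the semidirect product by $\ZZ$ of the group of maps $\ZZ \to K$ which are trivial near $-\infty$ and constant near $+\infty$. We identify $K$ with the maps supported at $0$. Then $K$ has infinitely many commuting conjugates in $W(K)$. Moreover each element of $K$ is the commutator of a step function with the shift. We pass from stage $i$ to stage $i+1$ in three steps.

\medskip\noindent\emph{Step 1.} Replace $\Omega_i$ by $\Prob(\Omega_i)$. Call an ordered triple of distinct points of this set \emph{small} if its $\ell^1$-diameter is at most $\delta_i$.

\medskip\noindent\emph{Step 2.} For each pair $(\tau, \tau')$ of small triples with $c(\tau) = c(\tau')$ in $V$, add a free generator $t$ to $A_i$. Let $A'$ be the resulting multiple HNN extension over the trivial group. To each vertex $gA_i$ of its Bass--Serre tree attach a copy $g\Prob(\Omega_i)$. Along the edge from $gA_i$ to $gtA_i$, identify $gt\tau$ with $g\tau'$. We obtain an $A'$-set $\Omega'$ in which $t\tau = \tau'$, and each copy embeds in $\Omega'$ since the gluing follows a tree. By \eqref{eq:small} and Lemma~\ref{lem:glue}, the cocycle extends to an invariant cocycle on $\Omega'$ of norm at most $r_{i+1}$.

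\medskip\noindent\emph{Step 3.} Form a star-shaped graph of groups with central group $A'$, acting on $\Omega'$, and with leaves of two kinds.
\begin{itemize}
\item For each $x \in \Omega'$, with stabilizer $K < A'$, there is a leaf $W(K)$ with edge group $K$. It acts on a single point, which is glued to $x$.
\item For each $v \in V$ with $\|v\| < r_{i+1}$, there is a leaf $\mathrm{PSL}_2(\ZZ)$ with trivial edge group. It acts on a copy of $\mathbf P^1(\QQ)$, whose point $\infty$ is glued to $o$. The cocycle on this copy is $\mathrm{or} \cdot v$, where $\mathrm{or}$ is the orientation cocycle with $\mathrm{or}(0,1,\infty) = 1$.
\end{itemize}
Let $A_{i+1}$ be the fundamental group of this graph of groups. Let $\Omega_{i+1}$ be obtained by gluing copies of these sets along the Bass--Serre tree. Lemma~\ref{lem:glue} applies with $\delta = 0$, so the norm does not exceed $r_{i+1}$.

\medskip
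Put $A = \bigcup A_i$ and $\Omega = \bigcup \Omega_i$.

\begin{lem}\label{lem:stab}
The group $A$ is transitive on $\Omega$, and its point stabilizers have vanishing $\Hb$. Moreover $A$ is perfect and has no non-zero homogeneous quasi-morphism.
\end{lem}

\begin{proof}
By Step~3, each point stabilizer is perfect, and each of its finitely generated subgroups has infinitely many commuting conjugates in it. By Lemma~\ref{lem:commute}(ii) its $\Hb$ vanishes. In particular, it has no non-zero homogeneous quasi-morphism.

Let $x \neq y$ be points of $\Prob(\Omega_i)$ with $\|x-y\|_1 \leq \delta_i$, and pick two distinct points $z,z'$ strictly between them. The triples $(x,z,z')$ and $(y,z,z')$ are small, and $c$ vanishes on both. Hence some element of $A$ fixes $z$ and maps $x$ to $y$. Transitivity follows by subdividing segments.

Given $g \in A_i$, let $x$ be the average of the points $o, go, \dots, g^{n-1}o$. Then $\|gx - x\|_1 \leq 2/n$. For large $n$ the preceding paragraph provides an element $t$ which has a fixed point and satisfies $tx = gx$. So $g = t \cdot (t\inv g)$ is a product of two elements of point stabilizers, which gives the last two assertions.
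\end{proof}

\subsection{Identification of the bounded classes}

A bounded invariant real cocycle $k$ on $\Omega$ defines a class $[k] \in \Hb(A)$, represented by $(g_0,g_1,g_2) \mapsto k(g_0 o, g_1 o, g_2 o)$. This class does not depend on the base point.

\begin{lem}\label{lem:descent}
Every class in $\Hb(A)$ is of the form $[k]$.
\end{lem}

\begin{proof}
Let $\tilde A$ and $q$ be attached to the class as in Section~\ref{sec:prel}. By Lemma~\ref{lem:stab}, the map $q$ is a homomorphism on the preimage of the stabilizer of $o$. Its kernel $K$ there is a lift of this stabilizer. Put $q'(g) = \sup q(KgK)$ and $q''(g) = \frac12 (q'(g) - q'(g\inv))$. The map $q''$ is $K$-bi-invariant, is at bounded distance from $q$, and satisfies $q''(tg) = t + q''(g)$ for $t \in \RR$. Hence
$$k(g_0 o, g_1 o, g_2 o) = q''(\tilde g_0\inv \tilde g_2) - q''(\tilde g_0\inv \tilde g_1) - q''(\tilde g_1\inv \tilde g_2)$$
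is a well-defined bounded invariant cocycle on $\Omega = Ao$, and it represents the given class.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:countable}]
Consider the linear map $E^* \to \Hb(A)$ given by $\xi \mapsto [\xi \circ c]$. It has norm at most~$1$.

The class $[\mathrm{or}]$ of $\mathrm{PSL}_2(\ZZ)$ has norm~$1$. Indeed the stabilizers in $\mathbf P^1(\QQ)$ are amenable, so norms may be computed with invariant alternating cochains on that set \cite{Monod}. An invariant antisymmetric $1$-cochain vanishes on the three sides of $(0,1,\infty)$, since each of them is reversed by an involution. So every representative takes the value $1$ on this triple. Restricting to the leaves of Step~3, we obtain $\|[\xi \circ c]\| \geq |\xi(v)|$ whenever $\|v\| < 1$. Our map is thus isometric.

To prove surjectivity, let $k$ be a bounded invariant real cocycle on $\Omega$. Fix $i$ and an integer $m \geq 2/\delta_i$. For $x,y \in \Omega_i$, cut the segment from $x$ to $y$ in $\Prob(\Omega_i)$ into $m$ equal steps. Let $f_i(x,y)$ be the value of $k$ on any oriented $2$-chain whose boundary is the edge $(x,y)$ minus the sum of these steps. The map $f_i$ is antisymmetric and $A_i$-invariant.

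Given distinct $x,y,z \in \Omega_i$, cut the triangle which they span in $\Prob(\Omega_i)$ into $m^2$ triangles in the standard way. Oriented coherently, these are small triples on which $c$ takes the value $c(x,y,z)/m^2$. By Step~2, the value of $k$ on them depends only on $c(x,y,z)$. It is zero if $c(x,y,z) = 0$, because a small triple is then equivalent to its odd permutations. The cocycle identity therefore gives
\begin{equation}\label{eq:decomp}
k = \xi_i \circ c + df_i \qquad \text{on } \Omega_i^3
\end{equation}
for some function $\xi_i \colon c(\Omega_i^3) \to \RR$ with $\xi_i(0) = 0$.

If $i \geq 1$ and $\|v\| < r_i$, then $\Omega_i$ contains a copy of $\mathbf P^1(\QQ)$ with cocycle $\mathrm{or} \cdot v$. For every $j \geq i$, the map $f_j$ vanishes on the sides of $(0,1,\infty)$ in this copy, so that $\xi_j(v) = k(0,1,\infty)$. We denote this common value by $\xi(v)$. It defines a bounded function on the open unit ball of $V$. By \eqref{eq:decomp} we have $k = \xi \circ c + df_{i+1}$ on $\Omega_i^3$. In particular $\xi \circ c$ is a cocycle.

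By \eqref{eq:tetra}, it follows that $\xi(v - w) = \xi(v) - \xi(w)$ when $\|v\|, \|w\| < 1/4$. Applying the cocycle identity to a triangle and the midpoint of one of its sides, we also get $\xi(v) = 2\xi(v/2)$ when $\|v\| < 1$. Hence $\xi$ extends to an additive map on $V$, which is bounded on the unit ball and so defines an element of $E^*$.

The class $[k] - [\xi \circ c]$ has trivial image in $H^2(A_i, \RR)$ for all $i$. Since homology commutes with increasing unions, it has trivial image in $H^2(A, \RR)$. It therefore comes from a homogeneous quasi-morphism, and vanishes by Lemma~\ref{lem:stab}. In view of Lemma~\ref{lem:descent}, we conclude that $\Hb(A) \cong E^*$.

\smallskip
Assume finally that the open unit ball of $V$ is recursively enumerable. We check by induction, uniformly in $i$, that equality is decidable in $A_i$ and in $\Omega_i$, and that the action and the cocycle are computable. The seminorm enters the construction only through the open balls of radius $1/4$ and $r_{i+1}$, which can be listed without repetition. The pairs $(\tau,\tau')$ of Step~2 form a decidable set. In Steps~2 and~3, membership in the edge groups is decidable, so reduced forms and geodesics in the Bass--Serre trees are computable. Two points are compared by following the identifications along a geodesic. The cocycle of Lemma~\ref{lem:glue} is given by an explicit formula involving finitely many points. Thus $A$ has solvable word problem, and in particular it is recursively presented.
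\end{proof}

\section{Groups of locally constant maps and finite generation}\label{sec:fg}

\subsection{Extending cocycles by integration}

Let $I = \{1, \dots, 5\} \times \NN$ and $i_0 = (1,0)$. Let $\Gamma$ be the group of those permutations of $I$ which, outside a finite set, have the form $(j,n) \mapsto (\pi(j), n + m_j)$ with $\pi \in \Alt(5)$ and $m_j \in \ZZ$. Thus $\Gamma = H_5 \rtimes \Alt(5)$, where $H_5$ is Houghton's group. The group $\Gamma$ is amenable and highly transitive on $I$. It is finitely presented by \cite{Brown}, and so are its point stabilizers, which contain a copy of $H_5$ with finite index. It is also perfect. Indeed $[H_5,H_5]$ is the group of finitary permutations, and the quotient $\{(m_j) \mid \sum m_j = 0\}$ has trivial coinvariants under $\Alt(5)$.

Let $\Sigma$ be a finite set with at least five elements. Let $X = \Sigma^I$, with the uniform product measure $\mu$. The permutational wreath product
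$$\Lambda = \Big( \bigoplus_I \Alt(\Sigma) \Big) \rtimes \Gamma$$
acts on $X$ and preserves $\mu$. It is perfect and amenable. It is finitely presented by Cornulier's criterion \cite{Cornulier}, because $\Gamma$ is finitely presented, has finitely generated stabilizers, and has finitely many orbits on $I \times I$. A \textbf{cylinder} is a subset of $X$ defined by prescribing finitely many coordinates. Any two cylinders of the same measure lie in the same $\Lambda$-orbit.

For a countable group $P$, let $C(X,P) < B(X,P)$ be the groups of locally constant maps and of Borel maps from $X$ to $P$. We put
$$P^\sharp = C(X,P) \rtimes \Lambda,$$
and identify $P$ with the subgroup of constant maps. For a clopen set $U$, we write $C(U,P)$ for the maps in $C(X,P)$ supported in $U$, and $p_U$ for the map equal to $p$ on $U$ and trivial elsewhere.

\begin{lem}\label{lem:sharp}
Each class in $\Hb(P)$ extends to a class of the same norm on $B(X,P) \rtimes \Lambda$, and restriction gives $\Hb(P^\sharp) \cong \Hb(P)$. For $\kappa \in \Hb(P^\sharp)$ and a cylinder $U$, we have
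\begin{equation}\label{eq:measure}
\kappa(p_U, p'_U) = \mu(U)\, \kappa(p,p').
\end{equation}
\end{lem}

\begin{proof}
A bounded invariant cochain $c$ on $P$ extends by the formula
$$(u_0\lambda_0, \dots, u_n\lambda_n) \mapsto \int_X c(u_0(x), \dots, u_n(x)) \, d\mu(x).$$
This extension is invariant, commutes with coboundaries and does not increase norms, which proves the first assertion.

Partition $X$ into $\Lambda$-translates of $U$. Since $\kappa$ is invariant under conjugation, Lemma~\ref{lem:commute}(i) gives \eqref{eq:measure}. By the same lemma, a class on $P^\sharp$ which vanishes on $P$ then vanishes on $C(X,P)$. It is therefore zero by Lemma~\ref{lem:amenable}(ii).
\end{proof}

\subsection{From countable groups to finitely generated groups}

\begin{prop}\label{prop:fg}
For each countable perfect group $A$, there is a finitely generated perfect group $Q$ with $\Hb(Q) \cong \Hb(A)$. If $A$ is recursively presented, then so is $Q$.
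\end{prop}

\begin{proof}
Take $\Sigma = \{0, \dots, 4\}$ and enumerate $I$ as $i_0, i_1, i_2, \dots$. Let $W_n$ be the cylinder $x(i_1) = \dots = x(i_n) = 0$, and let $U_k = W_{k-1} \cap \{x(i_k) = 1\}$. Let $(a_k,b_k)_{k \geq 1}$ list each element of $A \times A$ infinitely often. Define $f, f' \in B(X,A)$ to be trivial off $\bigcup U_k$, and for $x \in U_k$ put
$$f(x) = \begin{cases} a_k & \text{if } x(i_0) = 0,\\ a_k\inv & \text{if } x(i_0) = 1,\\ 1 & \text{otherwise,}\end{cases}
\qquad
f'(x) = \begin{cases} b_k & \text{if } x(i_0) = 0,\\ b_k\inv & \text{if } x(i_0) = 2,\\ 1 & \text{otherwise.}\end{cases}$$
We record three families of relations in $B(X,A) \rtimes \Lambda$.

\smallskip\noindent (R1) Each of $f, f'$ is a product of two of its $\Lambda$-conjugates. This holds because $\Alt(\Sigma)$ is $2$-transitive on the values of the coordinate $i_0$.

\smallskip\noindent (R2) Let $\lambda_k \in \Lambda$ act on each of the coordinates $i_1, \dots, i_{k-1}$ by an even permutation with $0 \mapsto 0$, $1 \mapsto 2$, on $i_k$ by one with $0 \mapsto 2$, $1 \mapsto 1$, and trivially on the others. Then $\lambda_k U_k = U_k$, whereas $\lambda_k U_l$ is disjoint from all $U_j$ if $l \neq k$. Hence
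$$[f, \lambda_k f' \lambda_k\inv] = [a_k,b_k]_{U_k \cap \{x(i_0) = 0\}}.$$

\smallskip\noindent (R3) For each $n$, write $f = u_n f_n$ and $f' = u'_n f'_n$, where $u_n, u'_n \in C(X \setminus W_n, A)$ and $f_n, f'_n$ are supported in $W_n$. For $\lambda \in \Lambda$, call $\lambda f_n \lambda\inv$ and $\lambda f'_n \lambda\inv$ \emph{tails over $\lambda W_n$}. A tail over $W$ commutes with $C(X \setminus W, A)$, and tails over disjoint sets commute.

\smallskip
Let $Q$ be obtained from $A^\sharp$ by adding two generators $f, f'$ subject only to (R1)--(R3), where $f_n$ and $f'_n$ now abbreviate $u_n\inv f$ and $(u'_n)\inv f'$. Since $A$ is perfect and each pair is listed infinitely often, the $\Lambda$-conjugates of the elements in (R2) generate $C(X,A)$. So $Q = \langle \Lambda, f, f' \rangle$ is finitely generated, and it is perfect by (R1). If $A$ is recursively presented, we can list the pairs $(a_k,b_k)$ effectively, and the presentation of $Q$ is then recursively enumerable.

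By Lemma~\ref{lem:sharp} and the homomorphism $Q \to B(X,A) \rtimes \Lambda$, each class of $A$ extends to $Q$ with the same norm. It remains to show that a class $\kappa \in \Hb(Q)$ which vanishes on $A$ is zero. By Lemma~\ref{lem:sharp} it vanishes on $A^\sharp$. Let $g,h$ lie in the kernel of $Q \to \Lambda$. They are words in $C(X,A)$ and in the conjugates of $f,f'$ by a finite set $F \subset \Lambda$.

Fix $m$. We can choose $m$ coordinates and an integer $n$ such that the cylinder $W$ on which these coordinates are $0$ contains $\lambda W_n$ for all $\lambda \in F$. Let $D$ be generated by $C(W,A)$ and by the tails over subsets of $W$. By (R3), the group $D$ commutes with $C(X \setminus W, A)$, and $g,h$ lie in the product of these two groups. Lemma~\ref{lem:commute}(i) yields $\kappa(g,h) = \kappa(g',h')$ for some $g',h' \in D$. As $W$ has $5^m$ disjoint translates, the group $D$ has $5^m$ commuting conjugates, and so $|\kappa(g,h)| \leq 5^{-m} \sup|\kappa|$. Thus $\kappa$ vanishes on the kernel of $Q \to \Lambda$, and we conclude by Lemma~\ref{lem:amenable}(ii).
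\end{proof}

\section{Finite presentations}\label{sec:fp}

\subsection{A finitely presented cover}\label{sec:cover}

Let $P$ be a finitely presented perfect group. For $i \in I$, let $N_i \simeq P^\Sigma$ be the group of maps $X \to P$ which depend only on the coordinate $i$. We have $[p_U, p'_{U'}] = [p,p']_{U \cap U'}$. Since $P$ is perfect, it follows that for finite non-empty $J \subset I$ the groups $N_i$ with $i \in J$ generate all maps depending only on $J$.

Let $N$ be the quotient of the free product of the $N_i$ by all relations of $C(X,P)$ which involve at most three of them. The group $N$ is perfect and maps onto $C(X,P)$. A map depending on at most three coordinates has a canonical lift to $N$, which we denote by the same symbol. We put $\widehat P = N \rtimes \Lambda$.

\begin{lem}\label{lem:cover}
The groups $\widehat P$ and $N \rtimes \Gamma$ are finitely presented. The kernel of $N \to C(X,P)$ is central in $N$.
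\end{lem}

\begin{proof}
The group $(\ast_i N_i) \rtimes \Lambda$ is obtained from $N_{i_0} * \Lambda$ by prescribing the action on $N_{i_0}$ of the stabilizer of $i_0$ in $\Lambda$. This stabilizer is finitely generated, so finitely many relations suffice. Since $\Gamma$ is $3$-transitive, it remains to impose the relations of a single triple of coordinates. These follow from finitely many, because a finite power of $P$ is finitely presented. The same argument applies to $N \rtimes \Gamma$.

The quotient $\bar N = N/Z(N)$ has trivial centre, since $N$ is perfect. For $i \in I$ and $\sigma \in \Sigma$, let $\bar N_{i,\sigma} < \bar N$ be generated by the maps which are supported in $\{x(i) = \sigma\}$ and depend only on $i$ and one other coordinate. For fixed $i$, these groups generate $\bar N$, and they commute pairwise by relations involving three coordinates. Hence $\bar N$ is their direct product. Let $e_{i,\sigma}$ be the corresponding projections.

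In a group with trivial centre, each direct factor is the centralizer of its complement, and hence is preserved by the projections of any other direct decomposition. So all the $e_{i,\sigma}$ commute. To a cylinder $U$ we may thus attach the product $e_U$ of the projections given by its defining conditions. The assignment $p_U \mapsto e_U(p)$ is compatible with subdivision of cylinders, and defines a homomorphism $C(X,P) \to \bar N$. On each $N_i$ it agrees with the quotient map. Hence $N \to \bar N$ factors through $C(X,P)$.
\end{proof}

By the \textbf{values} of an element of $N$ we mean those of its image in $C(X,P)$.

\begin{lem}\label{lem:values}
Let $K$ be a $\Lambda$-invariant normal subgroup of $N$. There is a normal subgroup $R$ of $P$, containing all values of all elements of $K$, such that $P/R$ has trivial centre and every element of $N$ with values in $R$ is central modulo $K$.
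\end{lem}

\begin{proof}
By Lemma~\ref{lem:cover}, the quotient of $N/K$ by its centre has the form $C(X,P)/L$, where $L$ is $\Lambda$-invariant and contains the image of $K$. This quotient has trivial centre. Let $u \in L$ be equal to $p$ on a cylinder $U$. Each commutator of $p_U$ with an element of $C(X,P)$ is a commutator of $u$ with an element of $C(U,P)$, and so lies in $L$. Hence $p_U \in L$. The same applies to smaller cylinders and to their translates. Therefore $L = C(X,R)$, where $R = L \cap P$, and this subgroup $R$ has the required properties.
\end{proof}

\subsection{Stationary classes}

Let $F$ be a free group on a finite set $Y$, and let $\mathcal R \subset F$ be a finite set such that $P = \langle Y \mid \mathcal R \rangle$ is perfect. Let $(\psi_\sigma)_{\sigma \in \Sigma}$ be endomorphisms of $F$. They induce endomorphisms of the group
$$\bar P = \langle Y \mid \psi_{\sigma_1} \cdots \psi_{\sigma_n}(\mathcal R), \ n \geq 0, \ \sigma_j \in \Sigma \rangle.$$
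We call a class in $\Hb(\bar P)$ \textbf{stationary} if it is fixed by the operator $\Psi = \frac{1}{|\Sigma|} \sum_\sigma \psi_\sigma^*$.

\begin{prop}\label{prop:stationary}
There is a finitely presented group $G$ such that $\Hb(G)$ is isometric to the space of stationary classes of $\bar P$.
\end{prop}

\begin{proof}
Let $s \colon I \to I$ be the injection $(j,n) \mapsto (j,n+1)$, whose image misses $i_0$. Transporting along $s$ and acting trivially on the other five coordinates, we obtain an endomorphism $\phi$ of $\Lambda$. We extend it to $\bar P^\sharp$ by
$$\phi(u)(x) = \psi_{x(i_0)}\big(u(x \circ s)\big) \qquad \text{for } u \in C(X, \bar P).$$
Let $\bar G$ be obtained from $\bar P^\sharp$ by adding a generator $t$ with $tgt\inv = \phi(g)$ for all $g$. Then $\bar G = L \rtimes \ZZ$, where $L$ is the direct limit of copies of $\bar P^\sharp$ along $\phi$.

We first compute $\Hb(\bar G) \cong \Hb(L)^{\ZZ}$. The $\ZZ$-invariant homogeneous cocycles on $L$ correspond bijectively to the $\phi$-invariant homogeneous cocycles $\kappa$ on $\bar P^\sharp$. This correspondence preserves the norms of the classes. Indeed, let $\kappa + db$ be another representative on $\bar P^\sharp$, with $b$ bounded. Represent each $g \in L$ by a sequence $(g_n)$ with $g_{n+1} = \phi(g_n)$ for large $n$, and let $b_L(g)$ be the limit of $b(g_n)$ along a fixed non-principal ultrafilter. Then $\kappa + db_L$ has supremum at most that of $\kappa + db$. Next, by \eqref{eq:measure} and Lemma~\ref{lem:commute}(i), the isometry $\Hb(\bar P^\sharp) \cong \Hb(\bar P)$ carries $\phi^*$ to $\Psi$. Thus $\Hb(\bar G)$ is isometric to the space of stationary classes.

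We now construct a finitely presented extension of $\bar G$ with abelian kernel; by Lemma~\ref{lem:amenable}(i) this will finish the proof. For $y \in Y$, write $y_{i,\sigma} = y_{\{x(i) = \sigma\}} \in N$. Let $\Phi(y_{i,\sigma}) \in N$ be the map equal to $\psi_{x(i_0)}(y)$ where $x(s(i)) = \sigma$, and trivial elsewhere. It depends on two coordinates. Let $G$ be obtained from $\widehat P$ by adding a generator $t$ and the relations
$$t \lambda t\inv = \phi(\lambda), \qquad t\, y_{i,\sigma}\, t\inv = \Phi(y_{i,\sigma}).$$
It suffices to impose them for generators $\lambda$ of $\Lambda$ and for one $i$, the others following by conjugation. So $G$ is finitely presented, and it maps onto $\bar G$.

Let $M < N$ be the kernel of $\widehat P \to \bar P^\sharp$, and let $M'$ be its image in $G$. The relations show that $tM't\inv \subseteq M'$. An element of $\bar P^\sharp$ is trivial in $\bar G$ if and only if it is killed by a power of $\phi$. Hence the kernel of $G \to \bar G$ is the increasing union of the groups $t^{-n} M' t^n$. It remains to show that $M'$ is abelian.

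Let $\mathbb F$ be the free group on the symbols $y_{i,\sigma}$. Choosing words for the $\Phi(y_{i,\sigma})$, we view $\Phi$ as an endomorphism of $\mathbb F$. It preserves the kernel $\mathbb K$ of $\mathbb F \to G$. For $x \in X$, let $\ev_x \colon \mathbb F \to F$ send $y_{i,\sigma}$ to $y$ if $x(i) = \sigma$ and to $1$ otherwise. Let $R_0$ be the normal subgroup of $F$ generated by all the $\ev_x(\mathbb K)$; it contains $\mathcal R$. As homomorphisms from $\mathbb F$ to $P$, we have
$$\ev_x \circ \Phi = \psi_{x(i_0)} \circ \ev_{x \circ s}.$$
Since $x(i_0)$ and $x \circ s$ can be prescribed independently, $R_0$ is invariant under every $\psi_\sigma$. It therefore contains the kernel of $F \to \bar P$. Apply Lemma~\ref{lem:values} to the kernel of $N \to G$. The resulting group $R$ contains the image of $R_0$, hence all values of elements of $M$. So $M'$ is central in the image of $N$, and in particular abelian.
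\end{proof}

\subsection{Encoding a recursive presentation}

We use the following form of Post's correspondence construction, due to Halava, Harju, Hoogeboom and Latteux \cite{HHHL}. \emph{For each recursively enumerable language $\mathcal L$ over a finite alphabet $\mathcal A$, there are finite alphabets $\Delta$ and $\Theta$, a letter $a \in \Theta$, and monoid homomorphisms $h \colon \Delta^* \to \mathcal A^*$ and $g_1, g_2 \colon \Delta^* \to \Theta^*$ such that}
\begin{equation}\label{eq:post}
\mathcal L = \{ h(w) \mid w \in \Delta^*, \ g_1(w) = a\, g_2(w) \}.
\end{equation}
Equality of two words will be expressed by the fact that two cylinders meet.

\begin{prop}\label{prop:fp}
For each finitely generated, recursively presented perfect group $Q$, there is a finitely presented group $G$ with $\Hb(G) \cong \Hb(Q)$.
\end{prop}

\begin{proof}
Let $Y_0$ be a finite generating set of $Q$. For each $y \in Y_0$ choose a relation $y = \prod_k [u_{y,k}, v_{y,k}]$ of $Q$. These relations define a finitely presented perfect group $P_0$ which maps onto $Q$. Write the language $\mathcal L$ of words over $Y_0^{\pm 1}$ which are trivial in $Q$ as in \eqref{eq:post}. Choose $\Sigma$ to contain $\Delta$, $\Theta$ and a further symbol $\#$. Form $\widehat{P_0} = N \rtimes \Lambda$ and fix a finite presentation of it whose generators include the constants $Y_0$.

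For a word $v = v_1 \cdots v_m$ over $\Sigma$, let $U(v)$ be the cylinder $\{x \mid x(1,k) = v_k \text{ for } 1 \leq k \leq m\}$. Choose $\gamma \in \Gamma$ with $\gamma(1,k) = (1,k+1)$ for all $k$. Then $U(vv') = U(v) \cap \gamma^{|v|} U(v')$. For $v, v' \in \Theta^*$, the cylinders $U(v\#)$ and $U(v'\#)$ meet if and only if $v = v'$.

Let $F$ be free on the generators of $\widehat{P_0}$ and on three further copies $Y_1, Y_2, Y_3$ of $Y_0$. By a \emph{tuple} we mean a family of elements of $F$ indexed by $Y_0$; words in $Y_0$ can be evaluated on tuples. For $v \in \Sigma^*$, fix a tuple $\pi_v$ of words in the generators of $\widehat{P_0}$ whose image in $P_0^\sharp$ is $(y_{U(v)})_y$. For tuples $\alpha, \alpha'$, define
$$(\alpha \wedge \alpha')(y) = \prod_k [u_{y,k}(\alpha), v_{y,k}(\alpha')], \qquad
v \cdot \alpha = \pi_v \wedge \big(\gamma^{|v|} \alpha \gamma^{-|v|}\big).$$
Consider a homomorphism $F \to P_0^\sharp$ extending the natural map on the generators of $\widehat{P_0}$. If it sends $\alpha$ and $\alpha'$ to $(y_U)_y$ and $(y_{U'})_y$, then it sends $\alpha \wedge \alpha'$ to $(y_{U \cap U'})_y$. If moreover $U = U(v')$, then it sends $v \cdot \alpha$ to $(y_{U(vv')})_y$.

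Let $\mathcal R$ consist of the relators of $\widehat{P_0}$, the relators of $P_0$ written in each of $Y_1, Y_2, Y_3$, and the words
\begin{equation}\label{eq:test}
\big[\, Y_3(y)\, y\inv, \ (Y_1 \wedge (a \cdot Y_2))(y') \,\big] \qquad (y,y' \in Y_0).
\end{equation}
These relators define a perfect group. We define endomorphisms $\psi_\sigma$ of $F$, all fixing the generators of $\widehat{P_0}$, by
$$\psi_\sigma(Y_1, Y_2, Y_3) = \begin{cases}
\big(g_1(\sigma) \cdot Y_1, \ g_2(\sigma) \cdot Y_2, \ h(\sigma) Y_3 h(\sigma)\inv\big) & \text{if } \sigma \in \Delta,\\
(\pi_\#, \pi_\#, Y_0) & \text{otherwise.}
\end{cases}$$
Let $\bar P$ be the associated group and let $B$ be the image of $\widehat{P_0}$ in it. By Proposition~\ref{prop:stationary}, it suffices to identify the space of stationary classes of $\bar P$ with $\Hb(Q)$.

\smallskip
We first show that restriction identifies this space with $\Hb(B)$. Every $\psi_\sigma$ fixes $B$ pointwise, and $\psi_\#$ is a retraction of $\bar P$ onto $B$. Thus $\Psi$ does not change the restriction of a class to $B$. On the classes which vanish on $B$ we have $\psi_\#^* = 0$, so $\Psi$ has norm at most $1 - 1/|\Sigma|$ there. By the contraction principle, each $\kappa \in \Hb(B)$ has a unique stationary extension, namely $\lim_n \Psi^n \psi_\#^* \kappa$. Its norm is at most $\|\kappa\|$, hence equal to $\|\kappa\|$.

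We next compare $B$ with $Q^\sharp$. For $w = \sigma_1 \cdots \sigma_n \in \Delta^*$, put $\varepsilon_w = \psi_\# \psi_{\sigma_n} \cdots \psi_{\sigma_1}$. Every composition of the $\psi_\sigma$ whose leftmost factor is $\psi_\#$ is equal to some $\varepsilon_w$. The images in $P_0^\sharp$ of $\varepsilon_w(Y_1)$, $\varepsilon_w(Y_2)$ and $\varepsilon_w(Y_3)$ are
$$\big(y_{U(g_1(w)\#)}\big)_y, \qquad \big(y_{U(g_2(w)\#)}\big)_y, \qquad \big(h(w)\, y\, h(w)\inv\big)_y .$$
So $\varepsilon_w$ sends the relator \eqref{eq:test} to an element of $N$ whose image in $P_0^\sharp$ is
\begin{equation}\label{eq:value}
\big[[h(w), y], y'\big]_U, \qquad \text{where } U = U(g_1(w)\#) \cap U(a\, g_2(w)\#),
\end{equation}
and it sends the other relators to words with trivial image. The set $U$ is non-empty precisely when $g_1(w) = a\, g_2(w)$, and then $h(w)$ is trivial in $Q$. Hence $\psi_\#$ induces a homomorphism $\bar P \to Q^\sharp$. It follows that the surjection $\widehat{P_0} \to Q^\sharp$ factors through $B$. In particular $B = \widehat{P_0}/K$ with $K < N$.

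Let $R < P_0$ be given by Lemma~\ref{lem:values} for this $K$. By \eqref{eq:post} and \eqref{eq:value}, it contains $[[r,y],y']$ for all $r \in \mathcal L$ and $y,y' \in Y_0$. Since $P_0/R$ has trivial centre, $R$ contains all $[r,y]$, and then all $r \in \mathcal L$. Thus the kernel of $B \to Q^\sharp$ is central in $N/K$. By Lemmas~\ref{lem:amenable}(i) and~\ref{lem:sharp}, we obtain $\Hb(B) \cong \Hb(Q^\sharp) \cong \Hb(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both conditions are necessary by Proposition~\ref{prop:necessary}. If $E$ is separable, then Propositions~\ref{prop:countable} and~\ref{prop:fg} provide a finitely generated perfect group $Q$ with $\Hb(Q) \cong E^*$. This proves (1). If $E$ is recursively presented, then so is $Q$, and Proposition~\ref{prop:fp} proves (2).

For the last assertion, write the group so obtained as $G = F/R$ with $F$ free of finite rank, and put $G_1 = F/[F,R]$. This group is finitely generated, and it is finitely presented if $G$ is. By Lemma~\ref{lem:amenable}(i), inflation gives $\Hb(G) \cong \Hb(G_1)$. The map $G_1 \to G$ lifts to every central extension of $G$, so inflation $H^2(G,\RR) \to H^2(G_1,\RR)$ is zero. Hence the comparison map of $G_1$ vanishes.
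\end{proof}

\appendix
\section{On subgroups of index two}

We keep the notation of \S\ref{sec:cover}, but let only $\Gamma$ act on $X$, so that there are many invariant measures.

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $P$ be the group of all lifts to $\RR$ of elements of Thompson's group $T$. Recall that $T$ is finitely presented and simple, and contains an element of order $n$ and rotation number $1/n$ for each $n$, see \cite{GS}. The group $P$ is a central extension of $T$ by the group generated by the unit translation $z$, so it is finitely presented. Its abelianization is generated by $z$, which has roots of all orders. So $P$ is perfect.

The space $\Hb(T)$ is spanned by the bounded Euler class, see \cite{FFL}. By Lemma~\ref{lem:amenable}(i), the same holds for $\Hb(P)$. Conjugation by the reflection $x \mapsto -x$ is an involutory automorphism $\iota$ of $P$, and it acts on $\Hb(P)$ by $-1$. It induces an automorphism of $N$ which commutes with $\Gamma$. Put
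$$H = N \rtimes \Gamma \qquad \text{and} \qquad G = H \rtimes \langle \iota \rangle.$$
Both groups are finitely presented by Lemma~\ref{lem:cover}, and $H$ has index two in $G$.

By Lemmas~\ref{lem:amenable} and~\ref{lem:cover}, the space $\Hb(G)$ embeds in the space of $\iota$-invariant classes of $C(X,P)$. For each cylinder $U$, such a class restricts to an $\iota$-invariant class on $\{p_U \mid p \in P\} \simeq P$, hence to zero. By Lemma~\ref{lem:commute}(i) it vanishes. Thus $\Hb(G) = 0$.

On the other hand, $p \mapsto p(0)$ is a quasi-morphism of $P$. For each $\Gamma$-invariant probability measure $\nu$ on $X$, the map
$$u\gamma \mapsto \int_X u(x)(0) \, d\nu(x)$$
is therefore a quasi-morphism of $C(X,P) \rtimes \Gamma$, which we pull back to $H$. Its homogenization takes the value $\nu(U)$ on any lift of $z_U$. Distinct Bernoulli measures are mutually singular, so they give linearly independent homogeneous quasi-morphisms. Since $H$ is perfect, no non-zero linear combination of these is a homomorphism. The space of non-trivial quasi-morphisms of $H$ is thus infinite-dimensional.
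\end{proof}

\end{document}
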